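# The Chen–Chvátal conjecture holds for all large graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Chvátal conjectured that a metric space on $n$ points has either a line containing every point or at least $n$ distinct lines. We prove that every connected bridgeless graph on $n$ vertices has $\Omega(n^{24/23})$ lines. Hence the conjecture holds for all but finitely many connected graphs. The best previous bound was $\Omega(n^{2/3})$. We also construct graphs with no universal line and only $O(n^{8/7})$ lines, which disproves the conjectured lower bound $\Omega(n^{4/3})$.

## 1. Introduction

Graphs are finite, simple and connected, with at least two vertices, and $d$ is the shortest-path metric. We write $[a_1a_2\cdots a_k]$ if $d(a_1,a_k)=\sum_i d(a_i,a_{i+1})$. Consecutive entries may coincide. The *line* generated by distinct vertices $a,b$ is
$$\overline{ab}=\{z:[zab]\text{ or }[azb]\text{ or }[abz]\}.$$
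It is *universal* if it contains every vertex. Let $\ell(G)$ be the number of distinct lines of $G$, and let $|G|$ be its number of vertices.

Chen and Chvátal [3] conjectured that every $n$-point metric space with no universal line has at least $n$ lines. The case of graphs is the subject of Chvátal's survey [6]. For graphs with no universal line, the successive lower bounds were:

- $\Omega(n^{2/7})$, by Chiniforooshan and Chvátal [4];
- $\Omega(n^{4/7})$, by Aboulker, Chen, Huzhang, Kapadia and Supko [1];
- $\Omega(n^{2/3})$, by Huang [7], valid for all metric spaces.

The conjecture is known for special classes, including chordal and distance-hereditary graphs (see [2]), graphs of diameter two [5], and graphs of diameter three [8]. Graphs of bounded diameter have $\Omega(n^{4/3})$ lines [1]. Conjecture 3 of [6] asserts the same bound for all graphs with no universal line.

We prove a superlinear bound with no restriction on the diameter.

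**Theorem 1.** *There is an absolute constant $c>0$ such that every graph in which $n$ vertices lie on cycles has at least $cn^{24/23}$ lines.*

Let $\operatorname{br}(G)$ be the number of bridges of $G$, and let $\operatorname{ul}(G)$ be the number of pairs that generate a universal line.

**Corollary 2.**

*(a) Only finitely many bridgeless graphs have fewer lines than vertices. In particular, the Chen–Chvátal conjecture holds for all sufficiently large graphs.*

*(b) All graphs with $\ell(G)+\operatorname{br}(G)<|G|$ arise from finitely many graphs by replacing bridges with paths.*

*(c) All sufficiently large graphs satisfy $\ell(G)+\operatorname{ul}(G)\ge |G|$.*

Part (b) answers a question of Aboulker, Matamala, Rochet and Zamora [2, Section 2]. Part (c) proves their Conjecture 2.3 for large graphs. Our second theorem disproves Conjecture 3 of [6].

**Theorem 3.** *There are arbitrarily large graphs $G$ with no universal line and $\ell(G)=O(|G|^{8/7})$.*

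We do not settle the Chen–Chvátal conjecture for the finitely many graphs below our threshold, or for general metric spaces.

**Method.** Matamala and Villarroel-Sepúlveda [8] extract structure from repetitions $\overline{xp}=\overline{xq}$ at a fixed vertex $x$, and repair the count with new lines generated by far-apart vertices. We carry out both steps in arbitrary diameter. Repetitions at a suitable vertex produce many long paths of a special kind, which we call corridors (Section 5). When pairs in two corridors generate the same line, their two outer ends generate a line from which those ends can be recovered (Section 4).

The study of all pairs generating one line follows [1, 7]. Lemmas 4 and 5 extend arguments of Matamala and Zamora [9] for pairs at distance two. The only result about lines that we quote is the following.

**Theorem A** ([4, Theorem 3]). *A metric space on $k\ge2$ points whose nonzero distances all equal $1$ or $2$ has $\Omega(k^{4/3})$ lines.*

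Throughout, $m=\ell(G)$ and all implied constants are absolute. A *branch vertex* is a vertex of degree at least three. Let $X$ consist of the branch vertices and their neighbours, and put $N=|X|$.

## 2. Pairs that generate the same line

Put
$$I[a,b]=\{z:[azb]\},\qquad I(a,b)=I[a,b]\setminus\{a,b\},\qquad S(a,b)=\{z:[abz]\}.$$
The *shadow* $S(a,b)$ contains $b$ and induces a connected subgraph. The line $\overline{ab}$ is the disjoint union of $S(b,a)$, $I(a,b)$ and $S(a,b)$.

A *bottleneck* of $I[a,b]$ is a vertex on every $a$–$b$ geodesic. Equivalently, it is the only vertex of $I[a,b]$ at its distance from $a$. We also note that
$$z\ne z',\quad d(x,z)=d(x,z')\ge2,\quad d(z,z')\le2\quad\Longrightarrow\quad z'\notin\overline{xz}.\tag{1}$$

**Lemma 4.** *Let $d(a,b)\ge2$ and $L=\overline{ab}$. Every edge of $G[L]$ with exactly one end in $S(a,b)$ joins $b$ to $I(a,b)$. Consequently, $L\setminus S(a,b)$ is the component of $G[L]-b$ containing $a$.*

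*Proof.* The function $d(a,\cdot)-d(b,\cdot)$ takes the values $\pm d(a,b)$ on the two shadows and changes by at most $2$ along an edge. So no edge joins the shadows. If $z\in S(a,b)$ is adjacent to $z'\in I(a,b)$, then $d(a,z)\le d(a,z')+1\le d(a,b)$, so $z=b$. Finally, $I(a,b)\cup S(b,a)$ is connected. ∎

Thus, within $G[L]$, the neighbours of $I(a,b)$ lie in $I[a,b]$, and the neighbours of $S(a,b)\setminus\{b\}$ lie in $S(a,b)$.

Two distinct pairs $\{a,b\}$ and $\{u,v\}$, each at distance at least two, are *separated* if $u,v\notin I(a,b)$ and $a,b\notin I(u,v)$. For an edge $cy$ define
$$\phi_{cy}(z)=d(y,z)-d(c,z)\in\{-1,0,1\}.$$
By the triangle inequality, $\phi_{cy}$ is nonincreasing along every geodesic starting at $c$.

**Lemma 5.** *If two separated pairs generate the same line $L$, they can be named $\{a,b\}$ and $\{u,v\}$ so that $[bauv]$. Moreover:*

*(i) $S(v,b)=S(a,b)$.*

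*(ii) Let $cy$ be an edge with $c\in I[a,b]\cup S(a,b)$ and $y\notin L$, and let $\phi=\phi_{cy}$. Then $\phi(u)>\phi(v)$. If $c\in S(a,b)$, then $\phi(a)=\phi(u)=0$ and $\phi(v)=-1$.*

We call $b,v$ the *outer ends*. They form the unique farthest pair among $a,b,u,v$, so the lemma also applies to the reversed sequence $v,u,a,b$.

*Proof.* Suppose that a $u$–$v$ geodesic meets $I(a,b)$. Its interior avoids $a$ and $b$, so by Lemma 4 its interior lies in $I(a,b)$. Then $u,v\in I[a,b]$, so the two pairs coincide, a contradiction.

Hence the connected set $I[u,v]$ avoids $I(a,b)$ and lies in one shadow, say $S(b,a)$. The connected set $I[a,b]\cup S(a,b)$ then avoids $I(u,v)$, so it lies in one shadow of the other pair, say $S(v,u)$.

Let $z\in S(a,b)$. Then $[zuv]$, and every $z$–$u$ geodesic lies in $S(v,u)\subseteq L$. By Lemma 4 it passes through $b$ and then $a$. Thus $[zbauv]$. This gives $[bauv]$ and $S(a,b)\subseteq S(v,b)$. The reverse inclusion follows from $[vab]$.

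In (ii) we have $[cauv]$, so $\phi(a)\ge\phi(u)\ge\phi(v)$. Equality $\phi(u)=\phi(v)$ would give $[yuv]$ and hence $y\in L$. If $c\in S(a,b)$, then $\phi(a)=1$ would give $[ycba]$ and again $y\in L$. Both assertions follow. ∎

Call a pair $\{a,b\}$ *regular* if $d(a,b)\ge2$ and $\overline{ab}\ne I[a,b]$.

**Lemma 6.** *Let $\mathcal K$ be a nonempty set of regular pairs generating $L$, and call their vertices ends. Let $T$ be a minimal subtree of $G[L]$ containing all ends. For each $\{a,b\}\in\mathcal K$, the path $T[a,b]$ has the following properties.*

*(i) The ends interior to it are exactly the ends in $I(a,b)$, and they are bottlenecks of $I[a,b]$.*

*(ii) Its interior vertices have degree two in $T$.*

*In particular, two pairs with edge-disjoint paths in $T$ are separated.*

*Proof.* Put $H=G[L]$. If $w\in I(a,b)$, every component of $H-w$ contains $a$ or $b$. So a cut vertex of $H$ lying in $I(a,b)$ separates $a$ from $b$.

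Let $\{u,v\}\in\mathcal K$ with $u\in I(a,b)$, and suppose that $u$ is not a cut vertex of $H$. Lemma 4 gives $S(v,u)=\{u\}$. By regularity $S(u,v)\ne\{v\}$, so $v$ is a cut vertex. Therefore $v$ lies in $S(a,b)\cup S(b,a)$ or on every $a$–$b$ geodesic. In each case $[vua]$ or $[vub]$ holds, contradicting $S(v,u)=\{u\}$.

So every end in $I(a,b)$ lies on every $a$–$b$ path in $H$. Lemma 4 gives $T[a,b]\subseteq I[a,b]$, and (i) follows. A further branch of $T$ at an interior vertex of $T[a,b]$ would stay in $I(a,b)$, again by Lemma 4. It would contain a leaf of $T$, which is an end. This contradicts (i). ∎

## 3. Vertices of degree two

A shortest cycle through a given edge $e$ is isometric. Otherwise a shortcut, together with one of the two arcs between its ends, would form a shorter closed walk using $e$ exactly once.

**Proposition 7.** *The number of vertices lying on cycles is $O\big(N+\sqrt{m(N+1)}\big)$.*

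*Proof.* A *thread* is a component of the subgraph induced by the degree-two vertices that lie on cycles. If $G$ is a cycle, we take a spanning path as its only thread. Otherwise every thread is a path meeting $X$. So there are at most $N+1$ threads, and all other vertices on cycles belong to $X$.

Let $P$ be a thread with $k\ge6$ vertices, and let $C$ be a shortest cycle containing it. Then $C$ is isometric. Number $C$ cyclically, starting with $P$, and put $h=\lfloor |C|/2\rfloor$. Consider the $\Omega(k^2)$ pairs $a<b$ in $P$ with $2\le b-a<\lfloor k/2\rfloor$.

For such a pair, $I[a,b]$ is a subpath of $P$, since a second geodesic would create a shorter cycle through $P$. Also,
$$S(a,b)\cap C=\{b,\dots,a+h\},\qquad \overline{ab}\cap C=\{b-h,\dots,a+h\}.$$
The second set is a proper arc of $C$, so it determines $a$ and $b$.

Suppose that such pairs from different threads generate the same line. They are separated, so we may name them with $[bauv]$, reversing the numbering of $C$ if necessary to keep $a<b$. By Lemma 5(i), the vertex $z=a+h$ satisfies $[zav]$. But both neighbours of $a$ lie on $C$, within distance $h=d(z,a)$ of $z$. So no geodesic from $z$ continues past $a$, a contradiction.

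All these lines are therefore distinct. Thus $\sum k^2=O(m)$, where the sum is over threads with $k\ge6$ vertices. Cauchy–Schwarz finishes the proof. ∎

It remains to bound $N$.

## 4. Corridors and the repair of repetitions

A *corridor* is a geodesic $P$ such that $[ycp]$ holds whenever $c,p\in P$ and $y\notin P$ is adjacent to $c$. Such a vertex $y$ is a *tooth at $c$*. Subpaths of corridors are corridors, and every branch vertex of a corridor has a tooth.

For distinct $a,b\in P$, the definition gives three facts:

- $I[a,b]$ is the subpath of $P$ from $a$ to $b$.
- A tooth at $c$ lies in $\overline{ab}$ if and only if $c\notin I(a,b)$.
- A tooth at $b$ lies in $S(a,b)$.

**Proposition 8.** *If $G$ has $t$ vertex-disjoint corridors, each containing $2r+1$ branch vertices, where $r\ge2$, then $m=\Omega(tr^{3/2})$.*

*Proof.* In each corridor call the first $r$ branch vertices *left* and the last $r$ *right*. A *flag* consists of a left and a right vertex of one corridor. The teeth show that distinct flags in one corridor generate distinct lines.

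Two flags generating the same line therefore lie in different corridors and are separated. Naming them as in Lemma 5 gives a *repetition* $(b,a,u,v)$, which we identify with its reverse. An *exit* of $S(a,b)$ is an edge $cy$ with $c\in S(a,b)\setminus\{b\}$ and $y\notin\overline{ab}$.

**Step 1: we may assume that $S(a,b)$ and $S(u,v)$ have exits in every repetition.**

In a given corridor, let $b_0$ be the first right vertex, if any, that belongs to a flag $\{a_0,b_0\}$ for which $S(a_0,b_0)$ has no exit. By Lemma 4, the set $\Sigma=S(a_0,b_0)\setminus\{b_0\}$ is a union of components of $G-b_0$. It contains a tooth $y$ at $b_0$, and it contains no left vertex of this corridor.

Suppose that a later right vertex $b$ is an outer end of a repetition $(b,a,u,v)$. Since $[b_0av]$, we have $v\notin\Sigma$, so $\phi_{b_0y}(v)=1$. But $b_0\in I(a,b)$ and $y\notin\overline{ab}$, so this contradicts Lemma 5(ii).

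It therefore suffices to discard the flags containing $b_0$, and to do the same symmetrically on the left. There remain $F\ge t(r-1)^2$ flags, and we consider only these.

**Step 2: the line $\overline{bv}$ determines the pair $\{b,v\}$ of outer ends.**

Suppose that repetitions $(b,a,u,v)$ and $(b',a',u',v')$ satisfy $\overline{bv}=\overline{b'v'}=M$, with $\{b,v\}\ne\{b',v'\}$. Let $cy$ be an exit of $S(a,b)$ and put $\phi=\phi_{cy}$. Since $S(v,b)=S(a,b)$, the pair $\{b,v\}$ is regular, and Lemma 4 gives $y\notin M$. Likewise $\{b',v'\}$ is regular. By Lemma 5(ii),
$$\phi(u)=0,\qquad \phi(v)=-1.$$

If $\{b,v\}$ and $\{b',v'\}$ were separated, we could assume by symmetry that $b$ is one of their outer ends. Lemma 5(ii), applied to these two pairs, would then give $\phi(v)=0$. So they are not separated.

Apply Lemma 6 to these two pairs. Their paths share an edge, so $T$ is a path. After reversing one repetition if necessary, $b$ and $b'$ both precede $v$ and $v'$ on $T$. Assume by symmetry that $b'\in T[b,v]$, so $b'$ is a bottleneck of $I[b,v]$.

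The vertices $v$ and $v'$ lie in the same component of $G[M]-b'$. By Lemma 4 for $\{b',v'\}$, this component is $M\setminus S(v',b')$. By Lemma 4 for $\{b,v\}$, and because $b'$ is a bottleneck, it is also $(I[b',v]\cup S(b,v))\setminus\{b'\}$. Taking complements and using Lemma 5(i) gives
$$S(a',b')=S(a,b)\cup I[b,b'].\tag{2}$$

By (2) and Lemma 4, $cy$ is also an exit of $S(a',b')$. Hence $\phi(u')=0$ and $\phi(v')=-1$. If $v'\in T[b,v]$, then $v'$ is a bottleneck of $I[b,v]$, so it lies on a geodesic through $c,b,u,v$. As $\phi$ is nonincreasing along this geodesic, $v'\in I[u,v]\setminus\{u\}$. In the same way, $v\in T[b',v']$ implies $v\in I[u',v']\setminus\{u'\}$.

These two implications are symmetric in the two repetitions, so their counterparts hold at the other end of $T$. In particular, $b'\in I[a,b]\setminus\{a\}$. If $b'\ne b$, then a tooth at $b'$ lies in $S(a',b')$ but not in $\overline{ab}$, contradicting (2). Thus $b=b'$, and symmetrically $v=v'$. This is a contradiction.

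**Step 3: counting.**

By Step 2, at most $m$ pairs occur as outer ends. Each occurs in at most $r$ repetitions, because the choice of $a$ determines the line and hence determines $u$. If $\mu_L$ flags generate $L$, Cauchy–Schwarz gives
$$F^2\le m\sum_L\mu_L^2\le m(F+2mr).$$
So $F=O(m\sqrt r)$, and the proposition follows. ∎

## 5. Finding corridors

**Lemma 9.**

*(i) Suppose that $[xpzq]$, $x\ne p$ and $\overline{xp}=\overline{xq}=L$. Then $\overline{xz}\subseteq L$, with equality if $z$ is a bottleneck of $I[x,q]$.*

*(ii) Let $p_0\cdots p_k$ be a geodesic with $[xp_0p_k]$ and $d(x,p_0)\ge2$. If all the lines $\overline{xp_i}$ are equal, then $p_1\cdots p_{k-1}$ is a corridor (possibly empty).*

*Proof.* (i) We have $S(z,x)\subseteq S(p,x)$, $I[x,z]\subseteq I[x,q]$ and $S(x,z)\subseteq S(x,p)$. Conversely, both shadows of $\{x,q\}$ lie in $\overline{xz}$. If $z$ is a bottleneck, so does $I[x,q]=I[x,z]\cup I[z,q]$.

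(ii) Let $y$ be a neighbour of $p_i$ off the geodesic, where $0<i<k$. Then $y$ has the same distance from $x$ as one of $p_{i-1},p_i,p_{i+1}$. By (1), $y$ is not on the common line. Since $y\notin\overline{xp_i}$, we get $d(x,y)=d(x,p_i)$. For every $j$, since $y\notin\overline{xp_j}$, we get
$$d(y,p_j)>|d(x,y)-d(x,p_j)|=d(p_i,p_j).$$
Thus $[yp_ip_j]$. The required condition for the teeth $p_0$ and $p_k$ is immediate. ∎

**Lemma 10.** *Every interval $I[a,b]$ has $O(m^{2/3})$ bottlenecks in $X$.*

*Proof.* Both neighbours of an interior bottleneck of degree two are bottlenecks. So it suffices to count the interior bottlenecks that are branch vertices.

Fix a geodesic $P$, ordered from $a$ to $b$. Each such bottleneck $c$ has a neighbour $y\notin P$. We have $[acy]$ or $[bcy]$, since otherwise $y$ would lie in $I[a,b]$ at the same distance from $a$ as $c$. By symmetry, it suffices to bound the length $k$ of a sequence $c_1<\dots<c_k$ of interior vertices of $P$ having neighbours $y_j\notin P$ with $[ac_jy_j]$.

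Let $q_j$ be the successor of $c_j$ on $P$, and put
$$\mathcal L_j=\{\overline{pq_j}:p\in P,\ p<c_j\}.$$
Every line in $\mathcal L_j$ omits $y_j$, by (1), and contains $y_l$ for all $l>j$. So the sets $\mathcal L_j$ are disjoint. Fix $j>k/2$ with $|\mathcal L_j|\le2m/k$.

List the lines $\overline{pq_j}$, for $p<c_j$, as $p$ moves away from $q_j$. Suppose that consecutive entries $L,L'$ differ. If $L$ occurs again later, Lemma 9(i) gives $L'\subseteq L$. If $L'$ has occurred earlier, it gives $L\subseteq L'$. Hence each change is at a last occurrence or a first occurrence. The list therefore consists of $h\le2|\mathcal L_j|\le4m/k$ constant stretches.

By Lemma 9(ii), the interiors of these stretches are corridors. Together they contain at least $j-1-2h$ of the vertices $c_i$.

Suppose that one corridor contains $s\ge2$ of these vertices. Take $c_i<c_l$ among the first $s-1$ of them. Then $q_l$ is in the corridor, and its teeth show that, for fixed $l$, the lines $\overline{c_iq_l}\in\mathcal L_l$ are distinct. This gives $\binom{s-1}{2}\ge(s-2)^2/2$ lines. Different corridors use different indices $l$, so they give different lines. By Cauchy–Schwarz,
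$$k/2-1\le j-1\le4h+\sqrt{2hm}=O(m/\sqrt k).$$
Hence $k=O(m^{2/3})$. ∎

The next argument is in the spirit of the treatment of antipodal pairs in [1].

**Lemma 11.** *The number of pairs in $X$ that are not regular is $O(Nm^{3/4}+m^{3/2})$.*

*Proof.* The lines of a metric subspace are restrictions of lines of $G$. Applying Theorem A to neighbourhoods shows that all degrees are $O(m^{3/4})$. This bounds the adjacent pairs.

It remains to show that if $s$ nonadjacent pairs $\{p,\bar p\}$ satisfy $I[p,\bar p]=L$ for one line $L$, then $\binom s2\le m$. All these pairs are at distance $D=\operatorname{diam}L$, and $d(p,z)+d(z,\bar p)=D$ for $z\in L$. In particular, they are disjoint.

For each two of the pairs, choose $p$ from one and $q$ from the other so that $D/2\le d(p,q)<D$. We claim that the resulting lines $\overline{pq}$ are distinct. If $D=2$, the line $\overline{pq}$ meets the union of the pairs in exactly $\{p,\bar p,q,\bar q\}$.

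Let $D\ge3$, and suppose that two choices give $\overline{pq}=\overline{uv}$. If $u\in I(p,q)$, then
$$d(\bar u,p)+d(\bar u,q)=2D-d(p,q)>d(p,q),\qquad |d(\bar u,p)-d(\bar u,q)|<d(p,q).$$
So $\bar u\notin\overline{pq}$, although $[uv\bar u]$. By symmetry, the two chosen pairs are separated, and Lemma 5 lets us assume $[qpuv]$. Since $d(q,v)\le D$, this forces $u=p$ and $v=\bar q$. Both choices thus came from the same two pairs, a contradiction. ∎

**Proposition 12.** $N=O(m^{11/12})$.

*Proof.* We may assume that $N\ge Km^{5/6}$, where $K$ is a large absolute constant.

**Step 1: long pairs.** Every triple in $X$ has a longest side. By averaging, there is a vertex $o$ such that at least $\binom N3/N$ pairs $\{p,q\}\subseteq X$ satisfy
$$d(p,q)\ge\max\{d(o,p),d(o,q)\}.$$
Call any pair of vertices of $G$ satisfying this inequality *long*. By Lemma 11, at least $N^2/7$ pairs in $X$ are long and regular. By the triangle inequality, if $\{x,p\}$ is long and $[xpz]$, then $\{x,z\}$ is long.

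Let $\mathcal K_L$ be the set of all long regular pairs generating $L$. When it is nonempty, let $T_L$ be its tree from Lemma 6. If two of the corresponding paths were vertex-disjoint, Lemma 5 would give $[bauv]$ with $a\ne u$. Then
$$d(b,v)>d(b,a)+d(u,v)\ge d(o,b)+d(o,v),$$
which is impossible. Pairwise intersecting subtrees of a tree have a common vertex, so all the paths contain some vertex $w$. They cover $T_L$, so by Lemma 6(ii) only $w$ can have degree greater than two. There are two cases.

- **$T_L$ is a path.** Then two of the pairs have paths covering $T_L$. By Lemmas 6(i) and 10, only $O(m^{2/3})$ ends lie in $X$.
- **$w$ has degree $s\ge3$.** We call $w$ the *centre* of $L$. Every pair in $\mathcal K_L$ contains $w$. By Lemma 5, the leaves $q_1,\dots,q_s$ satisfy $[q_iwq_j]$ for $i\ne j$. So $\overline{q_iq_j}$ contains no third leaf, and $\binom s2\le m$. By Lemma 4, $G[L]-w$ has at least three components.

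**Step 2: choosing a root.** Let $x\in X$ be an end of $\mathcal K_L$, where either $T_L$ is a path or $x$ is the centre. For a component $R$ of $T_L-x$, call the set
$$\{z\in R:\{x,z\}\in\mathcal K_L\}$$
an *arm at $x$* if it is nonempty. The arms at a fixed $x$ are disjoint. By Step 1 there are $O(m^{5/3})$ arms in total.

Every long regular pair in $X$ can be written $\{x,z\}$ with $z$ in an arm at $x$. So for at least $N/14$ vertices $x\in X$, the arms at $x$ cover at least $N/14$ vertices of $X$. Fix such an $x$ with only $O(m^{5/3}/N)$ arms.

**Step 3: splitting the arms into paths.** Order an arm $A$ at $x$ by distance from $x$. Let $p$ and $q$ be its first and last vertices, and put $L=\overline{xq}$. Then $A$ consists exactly of the bottlenecks $z$ of $I[x,q]$ with $[xpzq]$. One inclusion is Lemma 6(i). Conversely, for such a bottleneck $z\ne q$, the pair $\{x,z\}$ is long and regular, and it generates $L$ by Lemma 9(i). So $z\in A$ by Lemma 6(i).

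A *gap* is a pair $\alpha,\beta$ of consecutive but nonadjacent vertices of an arm, with $\beta$ the later one. For a gap in $A$, the interval $I[x,q]$ contains two distinct vertices $z,z'$ at distance $d(x,\beta)-1$ from $x$. Both are adjacent to the bottleneck $\beta$. The pair $\{x,z\}$ is long and regular.

We have $\overline{xz}\subseteq L$ by Lemma 9(i). So, by Lemma 4, any neighbour of $z$ in $S(x,z)$ lies in $I[x,q]$, and it must equal $\beta$. Hence $G[\overline{xz}]-z$ has only two components, and $z$ is not the centre of $\overline{xz}$. It follows that $z$ belongs to an arm at $x$.

Moreover, $z$ is the last vertex of that arm. A later vertex $z''$ would satisfy $[xz\beta z'']$. This would give $z'\in\overline{xz''}=\overline{xz}$, contrary to (1).

The vertex $z$ determines $\beta$ and hence the gap. So there are no more gaps than arms at $x$. Cutting at the gaps divides the arms into $h=O(m^{5/3}/N)$ disjoint paths, each satisfying the hypothesis of Lemma 9(ii).

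**Step 4: counting.** Delete the ends of these paths. We obtain at most $h$ disjoint corridors containing at least $N/14-2h$ vertices of $X$. A path containing $s$ vertices of $X$ contains at least $(s-2)/3$ branch vertices. By the choice of $K$, the ratio $N/h$ is large, so the corridors contain at least $N/50$ branch vertices.

Put $r=\lfloor N/(300h)\rfloor\ge2$. Cut the corridors into pieces with exactly $2r+1$ branch vertices each. This wastes at most $2rh\le N/100$ branch vertices, so it gives $\Omega(N/r)$ pieces. By Proposition 8,
$$m=\Omega(N\sqrt r)=\Omega(N^2/m^{5/6}).$$
Hence $N=O(m^{11/12})$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Propositions 7 and 12 give
$$n=O\big(m^{11/12}+\sqrt{m\cdot m^{11/12}}\big)=O(m^{23/24}).$$
This proves Theorem 1. ∎

*Proof of Corollary 2.* (a) Every vertex of a bridgeless graph lies on a cycle, so Theorem 1 applies with $n=|G|$. A graph with no universal line is bridgeless, because the ends of a bridge generate a universal line.

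(b) Suppose that $n$ vertices lie on cycles. Contracting all edges that are not bridges leaves a tree with at least $|G|-n$ vertices. Thus $\operatorname{br}(G)\ge|G|-n-1$, and the hypothesis implies $m\le n$. By Theorem 1, both $n$ and $m$ are bounded. By Proposition 12, so is $N$, and hence so is the number of leaves. Suppressing the degree-two vertices that lie on no cycle leaves a graph of bounded order.

(c) Since $\operatorname{ul}(G)\ge\operatorname{br}(G)$, any counterexample is of the kind described in (b). If it is large, it contains a path of $\Omega(|G|)$ bridges whose interior vertices have degree two. Every pair on this path generates a universal line. So $\operatorname{ul}(G)=\Omega(|G|^2)$, a contradiction for large $|G|$. ∎

## 7. Proof of Theorem 3

We glue many copies of one graph at a vertex, as in X. Chen's example built from cycles [6, Section 3.4].

Fix an integer $g\ge2$ and put $r=g^2$. Take three paths $R_0,R_1,R_2$, called *rails* and indexed modulo $3$. They start at a common vertex $o$ and are otherwise disjoint. The *height* $h(v)$ is the distance from $o$ along the rail.

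For $j=1,\dots,r$, join the vertices of height $jg$ on $R_j$ and $R_{j+1}$ by an edge, called *rung $j$*. End each rail at its highest rung, and call the resulting graph $\Gamma$. Let $G$ consist of $g^4$ copies of $\Gamma$ glued at $o$. Then $|G|=\Theta(g^7)$ and $h(v)=d(o,v)$.

**There are $O(g^8)$ lines.** If $p,q\ne o$ lie in different copies, then $\overline{pq}$ is the union of their two rails. This accounts for $O(g^8)$ lines.

If $p,q$ lie in one copy, then $\overline{pq}$ contains all vertices outside that copy when $p$ and $q$ share a rail, and none of them otherwise. It therefore suffices to show that $\ell(\Gamma)=O(g^4)$.

There are $O(rg^2)=O(g^4)$ pairs in $\Gamma$ whose heights differ by at most $3g$. For the other pairs, define
$$e(u,v)=d(u,v)-h(v)+h(u).$$
This is the least cost of a walk from $u$ to $v$ when upward edges cost $0$, rungs cost $1$ and downward edges cost $2$. Also, $[uvw]$ holds exactly when $e(u,v)+e(v,w)=e(u,w)$.

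Suppose that $h(q)>h(p)+3g$. Any two rails are joined by a rung with height in $[h(p),h(p)+3g]$. So $e(p,q)\le1$, and for every $z$,
$$e(p,z)\le1+2\max\{0,h(p)+3g-h(z)\},\qquad e(q,z)\ge2(h(q)-h(z)).$$
Hence $[pqz]$ forces $h(z)\ge h(p)+3g$ and $e(p,z)\le1$. Using the rungs with heights in $[h(q)-3g,h(q)]$, we see in the same way that $[zpq]$ forces $e(z,q)\le1$.

Membership of $z$ in $\overline{pq}$ therefore depends only on the values of $\min\{e,2\}$ on $\{p,q,z\}$. These values record only whether there is a walk with no downward edge and with zero rungs or one rung.

Let $p'$ be the vertex just below $p$ on its rail, and suppose that neither height is divisible by $g$. Replacing $p$ by $p'$ changes none of these values for $z\notin\{p,p'\}$, and $[p'pq]$ holds. So $\overline{p'q}=\overline{pq}$. We can move $q$ upward in the same way. Thus the line depends only on the two rails and on the floors and ceilings of $h(p)/g$ and $h(q)/g$. This gives $O(r^2)=O(g^4)$ lines, as required.

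**There is no universal line.** Only a pair $p,q$ on a common rail could generate one. For such a pair, $I[p,q]$ is the rail segment between them, so $\overline{pq}$ is contained in the line generated by the first edge of that segment.

It suffices to show that a shortest cycle through each rail edge is odd. Such a cycle is isometric, so its vertex opposite the edge is equidistant from the two ends and is not on their line.

Let *layer $s$* consist of the rail edges between heights $(s-1)g$ and $sg$ in one copy. A cycle uses zero or two rails in each layer, and the layers it uses are consecutive. A cycle using at least three layers has length at least $6g>4g+3$. The remaining cycles are:

- for each $1\le j\le r-2$, one cycle of length $4g+3$ through rungs $j,j+1,j+2$;
- one cycle of length $2g+1$ through $o$ and rung $1$;
- one cycle of length $4g+1$ through $o$ and rung $2$;
- one cycle of length $4g+2$ through $o$ and rungs $1$ and $2$.

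These cycles cover every rail edge. The last is the only even one, and each of its edges lies on one of the two shorter cycles. Hence a shortest cycle through any rail edge is odd.

So $G$ has no universal line, and $\ell(G)=O(g^8)=O(|G|^{8/7})$. ∎

The best possible exponent for graphs with no universal line therefore lies between $24/23$ and $8/7$. Its exact value remains open.
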